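\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\qed}{\hspace*{20pt}$\Box$\bigskip}

\begin{document}

\title{End-to-end Distance for the Hierarchical Self-Avoiding Walk Below Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
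Brydges and Imbrie found the end-to-end distance of a weakly self-repelling walk on a four-dimensional hierarchical lattice, where the renormalization group tends to a Gaussian fixed point.

Here we treat every dimension $d<4$, in particular $d=3$, and every strength of repulsion, including strict self-avoidance. All critical trajectories converge to a single hyperbolic, non-Gaussian fixed point. At length $T$ the end-to-end distance is asymptotic to $T^\nu$ times a log-periodic amplitude. The exponent does not depend on the repulsion and satisfies $\max\{\frac12,\frac1d\}<\nu<\frac2d$. We also obtain the asymptotics of the partition function, with $\gamma=2\nu$, and the limit law of the endpoint. The proof uses no small parameter and no computer. It represents the linearized recursion by Gaussian random matrices and derives contraction from a trace inequality.
\end{abstract}

\tableofcontents

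\section{Introduction}

\subsection{Main results}

In three dimensions a self-avoiding walk of length $T$ is expected to reach a distance of order $T^\nu$, where $\nu$ exceeds $\frac12$ and does not depend on the strength of the repulsion; see \cite{MS}. The accepted explanation is that the renormalization group carries every critical model to the same non-Gaussian fixed point. Brydges, Evans and Imbrie \cite{BEI} put the problem on a hierarchical lattice, where the renormalization group is simpler. Brydges and Imbrie \cite{BI1,BI2} then determined the end-to-end distance on that lattice in four dimensions, for weak repulsion. There the coupling stays small on all scales. Below four dimensions it does not, and this is the case we solve.

Fix an integer $n\ge2$ and a real number $L>1$, and define the dimension $d$ by $n=L^d$. Let $\calG$ be the direct sum of countably many copies of $\mathbb{Z}_n$, and let $\calG_j$ be the sum of the first $j$ copies. Put $|x|=L^j$ for $x\in\calG_j\setminus\calG_{j-1}$, and $|0|=0$. A step of the free walk chooses a {\em level} $l\ge1$ with probability $(L^2-1)L^{-2l}$ and then adds a uniform element of $\calG_l$. Each such choice of level and increment has probability
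\[
p_l=(L^2-1)L^{-2l}n^{-l},
\]
so a step $x\neq0$ has probability proportional to $|x|^{-d-2}$. We consider two models.

In the {\em continuous model} the walk $\omega$ starts at $0$ and steps at rate one. If $\tau_T(y)$ is the time spent at $y$ before time $T$, we set
\[
P_\lambda(T,x)=E\Big(e^{-\lambda\sum_y\tau_T(y)^2};\ \omega(T)=x\Big),\qquad 0<\lambda<\infty .
\]
For $d=4$ this is the model of \cite{BEI,BI1}. In the {\em discrete model} the walk is $0=\omega(1),\omega(2),\dots,\omega(T)$, and
\[
P_\lambda(T,x)=E\Big(e^{-\lambda\#\{i<j:\ \omega(i)=\omega(j)\}};\ \omega(T)=x\Big),\qquad 0<\lambda\le\infty .
\]
The value $\lambda=\infty$ gives the strictly self-avoiding walk. In either model let $c_T=\sum_xP_\lambda(T,x)$, and let $E^T_\lambda$ be the expectation under which $\omega(T)$ has law $P_\lambda(T,\cdot)/c_T$. A single step has moments only of order $\alpha<2$, so those are the moments we use.

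\begin{theorem}\label{main}
Let $0<d<4$. There is an exponent $\nu$ with
\begin{equation}\label{nubounds}
\max\Big\{\frac12,\frac1d\Big\}<\nu<\frac2d ,
\end{equation}
and there are continuous, strictly positive functions $\mathcal A$ and $\mathcal B_\alpha$ $(0<\alpha<2)$ on $(0,\infty)$, invariant under $T\mapsto L^{1/\nu}T$. These depend only on $d$ and $L$. For either model and any $\lambda$ there are $\beta^c\in\mathbb R$ and $\kappa>0$ such that the following hold as $T\to\infty$.
\begin{itemize}
\item[(1)] $E^T_\lambda(|\omega(T)|^\alpha)^{1/\alpha}\sim\mathcal B_\alpha(T/\kappa)\,(T/\kappa)^\nu$.
\item[(2)] $c_T\sim\kappa^{-1}\mathcal A(T/\kappa)\,(T/\kappa)^{\gamma-1}e^{\beta^cT}$, where $\gamma=2\nu$.
\item[(3)] If $T/(\kappa L^{j/\nu})\to y\in(0,\infty)$ with $j$ an integer, then $L^{-j}|\omega(T)|$ converges in distribution to a law on $\{L^k:k\in\mathbb Z\}$ which depends only on $d,L,y$.
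\end{itemize}
\end{theorem}

Thus in three dimensions $\frac12<\nu<\frac23$. An arbitrarily weak repulsion and strict self-avoidance lead to the same exponent, the same amplitudes and the same limit laws, after a change in the unit of length $\kappa$.

\bigskip
{\bf Conventions.} Throughout, $0<d<4$ and
\[
s=L^{d-2}=n/L^2,\qquad t=1-L^{-2}.
\]
Positive constants $c,C$ may change from line to line. They may depend on $d$, $L$ and the model or initial potential under discussion, but never on the scale. Inequalities and absolute values of sequences are taken term by term.

\subsection{Green's functions and the recursion}

A {\em path} is a sequence $x_1,\dots,x_m$ in $\calG$, $m\ge1$, together with levels $l_1,\dots,l_{m-1}$ such that $x_{i+1}-x_i\in\calG_{l_i}$. Let $Z=(Z_k)_{k\ge1}$ belong to the complex Banach space $\BB$ with norm $\|Z\|=\sum_k2^k|Z_k|$. The weight of a path is $\prod_ip_{l_i}$, multiplied by $Z_k$ for each site visited exactly $k\ge1$ times. Let $G_Z(x)$ be the total weight of paths from $0$ to $x$, and let $\chi(Z)=\sum_xG_Z(x)$.

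The Green's function is $G_\lambda(\beta,x)=\int e^{-\beta T}P_\lambda(T,x)\,dT$, with a sum over $T\ge1$ in the discrete model. It equals $G_{Z(\beta)}(x)$, where
\begin{equation}\label{Zbeta}
Z_k(\beta)=\int_0^\infty\frac{T^{k-1}}{(k-1)!}\,e^{-T-\beta T-\lambda T^2}dT
\qquad\mbox{or}\qquad
Z_k(\beta)=e^{-\beta k-\lambda k(k-1)/2},
\end{equation}
respectively. In the first case we have integrated out the holding times. In both cases $Z(\beta)$ is an entire function with values in $\BB$.

Put $g_Z(\tau)=1+\sum_kZ_k\tau^k/k!$ and define the renormalization map by
\begin{equation}\label{RZ}
(\calR Z)_k=(nL^2)^{-k}\sum_{m\ge k}\binom{m-1}{k-1}\Big(\frac tn\Big)^{m-k}(g_Z^n)^{(m)}(0).
\end{equation}
To write it in closed form, let $\Gamma_k$ be a sum of $k$ independent standard exponential variables, with $\Gamma_0=0$, and set
\begin{equation}\label{Q}
Q_m\phi(\tau)=e^{-\tau/t}\sum_{k\ge0}\frac{(\tau/t)^k}{k!}\,E\phi(t\Gamma_{k+m}),\qquad \tau\ge0 .
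\end{equation}
Up to normalization this is the transition operator of the squared Bessel process of dimension $2m$. In particular $Q_0$ maps $e^{-a\tau}$ to $e^{-a\tau/(1+ta)}$.

\begin{proposition}\label{rg}
\begin{itemize}
\item[(1)] $\calR$ is a continuous polynomial map of degree $n$ on $\BB$. Its coefficients are nonnegative, it has no constant term, and its derivative is compact at every point.
\item[(2)] Identify $\calG/\calG_1$ with $\calG$ by the shift, and let $B_y$ be the coset corresponding to $y$. If $Z\ge0$ or $\chi(|Z|)<\infty$, then $\sum_{x\in B_y}G_Z(x)=L^2G_{\calR Z}(y)$.
\item[(3)] The functions $F_Z=e^{-\tau}g_Z$ satisfy $F_{\calR Z}=Q_0[F_Z(\cdot/s)^n]$.
\end{itemize}
\end{proposition}

For $Z\ge0$ we call $V_Z=-\log F_Z$ the {\em potential} of $Z$. By (3), potentials evolve according to
\begin{equation}\label{RV}
\calR V=-\log Q_0\big[e^{-nV(\cdot/s)}\big].
\end{equation}
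The Gaussian fixed point is $V=0$. The high-temperature fixed point is $V=\tau$, that is, $Z=0$. Let $\calC$ be the class of $V\in C^2[0,\infty)$ such that $V(0)=0$, $V''$ is bounded, nonnegative and not identically zero, and $V'(\tau)>0$ for large $\tau$. We shall see that $\calR$ preserves $\calC$. We write $V_j=\calR^jV$, and call $V$ {\em critical} if the sequence $V_j'(0)$ is bounded and never positive. The heart of the paper is the following global statement.

\begin{theorem}\label{fixed}
The map $\calR$ has exactly one critical fixed point $V_*$ in $\calC$. There is $\vartheta=\vartheta(d,L)<1$ such that, for every critical $V\in\calC$ and every $R<\infty$,
\[
\sup_{[0,R]}|V_j-V_*|\le C(V,R)\,\vartheta^j .
\]
\end{theorem}

The next proposition applies this to our models and describes the linearization.

\begin{proposition}\label{linear}
\begin{itemize}
\item[(1)] $V_*=V_{Z^*}$ for some $Z^*\in\BB$ with $Z^*\ge0$. For each model there is $\beta^c$ such that $Z^{(j)}=\calR^jZ(\beta^c)$ satisfies $Z^{(j)}_k\le C3^{-k}$ and $\sum_j\|Z^{(j)}-Z^*\|<\infty$.
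\item[(2)] The derivative $A=\calR'(Z^*)$ has a simple eigenvalue $\mu$ with
\[
L^{d/2}<\mu<\min\{L^2,L^d\},
\]
and the rest of its spectrum lies in the open unit disc.
\item[(3)] The derivatives $A_j=\calR'(Z^{(j)})$ satisfy $\|A_{i+m-1}\cdots A_i\|\le C\mu^m$.
\end{itemize}
\end{proposition}

We define $\nu$ by $\mu^\nu=L$, so that (\ref{nubounds}) holds and $\mu^\gamma=L^2$. To invert the Laplace transform we need complex $\beta$ near $\beta^c$. Let $\be=(1,0,0,\dots)\in\BB$.

\begin{proposition}\label{unstable}
There is an entire function $W:\CC\to\BB$, depending only on $d$ and $L$, with $W(0)=Z^*$, $W_1'(0)<0$ and $\calR W(z)=W(\mu z)$, which has the following properties.
\begin{itemize}
\item[(1)] For each model there is $\kappa>0$ such that $\calR^jZ(\beta^c+z/(\kappa\mu^j))\to W(z)$, locally uniformly in $z$.
\item[(2)] $W(x)\to0$ as $x\to+\infty$.
\item[(3)] If $Z$ is $Z^*$ or one of the $Z^{(j)}$, and $0<c\le Z_1$, then $\calR^m(Z-c\be)\to0$.
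\end{itemize}
\end{proposition}

These results also give the critical Green's function, which has the same power law as that of the free walk when $d>2$.

\begin{corollary}\label{green}
For each model, $G_\lambda(\beta^c,x)\sim C_*|x|^{2-d}$ as $|x|\to\infty$, where $C_*\in(0,\infty)$ depends only on $d$ and $L$.
\end{corollary}

Section 2 proves Proposition \ref{rg}. It then derives Corollary \ref{green} and bounds in the complex plane from Propositions \ref{linear} and \ref{unstable}. Section 3 deduces Theorem \ref{main}. Section 4 proves Theorem \ref{fixed} and uses nothing from Sections 2 and 3. Section 5 proves Propositions \ref{linear} and \ref{unstable} from Theorem \ref{fixed} and Proposition \ref{rg}.

\subsection{Additional remarks}

The main task is to show that only one direction is unstable, without knowing the fixed point. The linearization of (\ref{RV}) is the transfer operator of a Gaussian chain of vectors in $\CC^2$ moving in the potential $V$. Its action on the area spanned by two perturbations is the transfer operator of a chain of complex $2\times3$ matrices, with potential $\tr V(XX^*)$. The curvature $V''$ is transported in the same way by a chain of $2\times2$ matrices.

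Now split a $2\times3$ matrix into a $2\times2$ matrix and a column. For convex $V$ the potential is superadditive under this splitting. Therefore the area grows more slowly than the product of the curvature and the length of one perturbation. On a critical trajectory the curvature stays bounded, so every direction but one contracts. Two other splittings give $\frac12<\nu<\frac2d$.

The argument relies on the hierarchical structure and says nothing about $\mathbb Z^3$. It gives no formula for $\nu$, which may depend on $L$. We do not decide whether the periodic amplitudes are non-constant, as they are for the free walk in \cite{BI1}.

\bigskip
{\bf Related work.} The reduction of the hierarchical walk to a recursion for one function is due to \cite{BEI}, where it comes from supersymmetry; we derive our version by counting paths. The plan of inverting the Laplace transform after estimating the Green's function at complex $\beta$ is taken from \cite{BI1}. On $\mathbb Z^d$, Hara and Slade \cite{HS} treated $d\ge5$, and Bauerschmidt, Brydges and Slade \cite{BBS} found the logarithmic correction to the susceptibility for weak repulsion in $d=4$. Mitter and Scoppola \cite{MSc} and Slade \cite{S} studied long-range weakly self-avoiding walks slightly below the critical dimension, where the fixed point is close to the Gaussian one. Hattori and Kusuoka \cite{HK} found the displacement exponent on the Sierpi\'nski gasket, where the recursion is finite-dimensional.

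For hierarchical spin models, non-Gaussian fixed points were constructed near four dimensions or for many components in \cite{BS,CE,GK}. Koch and Wittwer \cite{KW1,KW2} constructed one for the one-component model in $d=3$, with computer assistance. Hierarchical $O(N)$ fixed points, for a range of $N$ containing $0$, were computed numerically in \cite{G}. Hutchcroft \cite{H} obtained non-perturbative results for hierarchical percolation, and also reviews the perturbative restrictions in the earlier work on walks and spins.

We use three classical tools: the description of Wishart eigenvalues by K\"onig and O'Connell \cite{KO}, Rotfel'd's trace inequality \cite{R}, and Jentzsch's theorem \cite{Sch}. Reaching a second eigenvalue through an exterior square is a familiar device from the Gantmacher--Krein theory of total positivity. The function $W$ is obtained by the classical construction of Poincar\'e.

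\section{The Green's Function}

{\em Proof of Proposition \ref{rg}.} Formula (\ref{RZ}), completed by the constant term, expresses $g_{\calR Z}$ as a linear function of $g_Z^n$ with nonnegative coefficients. For $|a|<1/t$ this linear map sends
\begin{equation}\label{expo}
e^{na\tau}\mapsto e^{a'\tau},\qquad a'=\frac{a}{L^2(1-ta)} .
\end{equation}
If $\|Z\|\le r$, then the Taylor coefficients of $g_Z$ are dominated by those of $(1+r)e^{\tau/2}$. Hence $|(\calR Z)_k|\le(1+r)^n(L^2+1)^{-k}$. So $\calR$ maps bounded sets into compact sets, and by Cauchy's estimate so does its derivative. This proves (1).

Both sides of (3) are linear in $g_Z^n$, and by (\ref{expo}) they agree on $e^{na\tau}$. Differentiating in $a$ shows that they agree on monomials. Dominated convergence gives (3).

For (2), cut a path at all its steps of level at least $2$. Each piece lies in one coset of $\calG_1$. The sequence of these cosets, with the levels lowered by one, is a coarse path. Suppose the coarse path visits a given coset $k$ times. Written one after another, the $k$ pieces in that coset form a sequence of some number $m\ge k$ of sites. The sum of the site weights over all such sequences is $(g_Z^n)^{(m)}(0)$. There are $\binom{m-1}{k-1}$ ways to cut the sequence into $k$ pieces, and each of the $m-k$ remaining steps has weight $p_1=t/n$. The coset therefore contributes $(nL^2)^k(\calR Z)_k$. Since $p_l=p_{l-1}/(nL^2)$, and the coarse path has one step fewer than it has visits, the total weight of paths from $\calG_1$ to $B_y$ is $nL^2G_{\calR Z}(y)$. Now divide by the $n$ equivalent starting points. \qed

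{\em Proof of Corollary \ref{green}.} We first show that
\begin{equation}\label{Gzero}
\sup_jG_{Z^{(j)}}(0)<\infty,\qquad G_{Z^{(j)}}(0)\to G_{Z^*}(0).
\end{equation}
Let $Z\ge0$ and consider a path from $0$ to $0$ whose highest level is $i\ge1$. Merge its first and last visits into one marked visit, and delete its first step of level $i$. The result is a path in $\calG_i$ with free endpoints, levels at most $i$, and a marked visit to the origin. The original path can be recovered from it. After we sum over the mark, the origin carries the weight $v_k=kZ_{k+1}$ in place of $Z_k$.

By the preceding proof, the paths in $\calG_i$ with free endpoints and levels at most $i$ have total weight $(nL^2)^i(\calR^iZ)_1$. In the derivative of this quantity in the direction $v$, the $n^i$ sites contribute equally. Hence the part of $G_Z(0)$ with highest level $i$ is at most
\[
p_i\,n^{-i}(nL^2)^i\big((\calR^i)'(Z)v\big)_1=(L^2-1)\,n^{-i}\big((\calR^i)'(Z)v\big)_1 .
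\]
For $Z=Z^{(j)}$ this is at most $C(\mu/n)^i$, uniformly in $j$, by Proposition \ref{linear}. It is summable because $\mu<n$. For each fixed $i$ the contribution converges as $j\to\infty$, by domination with the sequence $C3^{-k}$. This proves (\ref{Gzero}).

Proposition \ref{rg}(2) gives $\sum_{x\in\calG_j}G_\lambda(\beta^c,x)=L^{2j}G_{Z^{(j)}}(0)$. By symmetry $G_\lambda$ depends only on $|x|$. Taking differences in $j$, we obtain the corollary with $C_*=tG_{Z^*}(0)/(1-n^{-1})$. This is positive since $G_{Z^*}(0)\ge Z_1^*>0$. \qed

For $B\subset\calG$ write $G(\beta,B)=\sum_{x\in B}G_\lambda(\beta,x)$. In the continuous model let $\tilde G$ be $G$ with the one-visit path omitted. In the discrete model let $\tilde G=G$.

\begin{proposition}\label{bounds}
Let $\re\beta>\beta^c$, with $|\im\beta|\le\pi$ in the discrete model, and put $\delta=|\beta-\beta^c|$. Then $\chi(|Z(\beta)|)<\infty$. For $i\ge0$ and $\delta\le1$,
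\begin{gather*}
|G(\beta,\calG)|\le C\delta^{-\gamma},\qquad |G(\beta,\calG_i)|\le C\min\{L^{2i},\delta^{-\gamma}\},\\
|G(\beta,\calG\setminus\calG_i)|\le CL^{-2i}\delta^{-2\gamma}.
\end{gather*}
For $\delta\ge1$ we have $|\tilde G(\beta,\calG)|+L^{2i}|\tilde G(\beta,\calG\setminus\calG_i)|\le C\delta^{-2}$.
\end{proposition}

{\em Proof.} If $\|Z\|\le1$, the site weights of a path with $m$ visits have product at most $2^{-m}$ in modulus. A step has level above $i$ with probability $L^{-2i}$. Summing over $m$ gives
\begin{equation}\label{ball}
\chi(|Z|)\le1,\qquad \sum_{x\notin\calG_i}G_{|Z|}(x)\le L^{-2i}\qquad(\|Z\|\le1).
\end{equation}
We have $|Z(\beta)|\le Z^{(0)}-c\be$ with $c=c(\beta)>0$. So Propositions \ref{unstable}(3) and \ref{rg}(2) show that $\chi(|Z(\beta)|)<\infty$.

We claim that
\begin{equation}\label{escape}
\|\calR^jZ(\beta)\|\le1\quad\mbox{for some $j$ with}\quad\mu^j\le C\max\{1,\delta^{-1}\}.
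\end{equation}
Each component of $\calR^jZ(\beta)$ is the Laplace transform of a positive measure. By Proposition \ref{unstable}(1) and the continuity theorem, each $W_k$ is the Laplace transform of a finite positive measure $\pi_k$ on $[0,\infty)$. The measure $\pi_1$ is not concentrated at $0$, because $W_1'(0)<0$. It is not concentrated at any other point either, because (\ref{RZ}) shows that $W_1(\mu z)-L^{-2}W_1(z)$ is the transform of a positive measure.

Consequently, for small $\epsilon$, we have $|W_1(z)|<Z_1^*$ on the compact set $\{\re z\ge0,\ \epsilon\le|z|\le\mu\epsilon\}$. On this set $|W(z)|\le Z^*-c\be$ for some $c>0$. By Proposition \ref{unstable}(3) there is $m$ such that $\|\calR^mW(z)\|<1$ on the whole set. Proposition \ref{unstable}(1) now gives (\ref{escape}) for $\delta$ less than some $\delta_0>0$.

For $\delta\ge\delta_0$, consider $(\calR Z(\beta))_1$. It is the Laplace transform of a measure which is absolutely continuous in the continuous model, and which charges both $1$ and $2$ in the discrete model. Hence $|\calR Z(\beta)|\le Z^{(1)}-c\be$ uniformly for $\delta\ge\delta_0$; in the continuous model we use the Riemann--Lebesgue lemma. Another use of Proposition \ref{unstable}(3) completes the proof of (\ref{escape}).

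Take $j$ as in (\ref{escape}), so that $L^{2j}\le C\max\{1,\delta^{-\gamma}\}$. Proposition \ref{rg}(2) and (\ref{ball}) give $|G(\beta,\calG)|\le L^{2j}$. For $i\ge j$ they also give
\[
|G(\beta,\calG_i)|\le L^{2j},\qquad |G(\beta,\calG\setminus\calG_i)|\le L^{4j-2i}.
\]
For every $i$ we have $|G(\beta,\calG_i)|\le G(\beta^c,\calG_i)\le CL^{2i}$, by (\ref{Gzero}). So the last display holds for $i<j$ as well, up to a constant. This proves all the bounds when $\delta$ stays in a bounded set.

For large $\delta$ in the continuous model, integration by parts in (\ref{Zbeta}) gives $|Z_1(\beta)|\le C\delta^{-1}$ and $\sum_{k\ge2}2^k|Z_k(\beta)|\le C\delta^{-2}$. The site weights of a path with $m\ge2$ visits then have product at most $C\delta^{-2}2^{-m}$. We sum as in (\ref{ball}). \qed

\section{End-to-End Distance for the Self-Avoiding Walk}

{\em Proof of Theorem \ref{main}.} Write $T=y\kappa\mu^j$, with $y$ in a fixed compact subset of $(0,\infty)$. Let $P(T,B)=\sum_{x\in B}P_\lambda(T,x)$. We invert the Laplace transform along
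\[
\beta=\beta^c+\frac z{\kappa\mu^j},\qquad \re z=1,
\]
restricted to $|\im\beta|\le\pi$ in the discrete model. In the continuous model we first remove the one-visit term $e^{-T-\lambda T^2}$. What remains is continuous in $T$ and has the integrable transform $\tilde G$. By Proposition \ref{bounds}, for $B=\calG$, $\calG_i$ or $\calG\setminus\calG_i$,
\begin{equation}\label{inversion}
e^{-\beta^cT}P(T,B)=\frac{L^{2j}}{\kappa\mu^j}\int_{\delta\le1}\frac{dz}{2\pi\mathrm i}\,e^{zy}L^{-2j}G(\beta,B)+O(1).
\end{equation}
In the last case the error is $O(L^{-2i})$. Since $\mu<L^2$, the prefactor tends to infinity.

For $B=\calG$ and $B=\calG_{j+k}$, the quantity $L^{-2j}G(\beta,B)$ is bounded by $C|z|^{-\gamma}$. This is integrable because $\gamma>1$. By Proposition \ref{rg}(2) it equals $\chi(\calR^jZ(\beta))$ and $L^{2k}G_{\calR^{j+k}Z(\beta)}(0)$, respectively.

We check that $\chi(Z)$ and $G_Z(0)$ are continuous at $Z=W(z)$ when $\re z>0$. We have $|W(z)|\le W(\re z)$, so Proposition \ref{unstable}(2) gives $\|\calR^m|Z|\|<1$ for some $m$. This inequality persists in a neighbourhood, where (\ref{ball}) gives $\chi(|Z|)\le L^{2m}$. On that neighbourhood both functions are bounded pointwise limits of polynomials, and so are analytic.

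Proposition \ref{unstable}(1) and dominated convergence now give, uniformly in $y$,
\begin{align}
\kappa\mu^jL^{-2j}e^{-\beta^cT}c_T-\varrho(y)&\to0,&
\varrho(y)&=\int\frac{dz}{2\pi\mathrm i}\,e^{zy}\chi(W(z)),\label{rho}\\
\kappa\mu^jL^{-2j}e^{-\beta^cT}P(T,\calG_{j+k})-\varrho_k(y)&\to0,&
\varrho_k(y)&=\int\frac{dz}{2\pi\mathrm i}\,e^{zy}L^{2k}G_{W(\mu^kz)}(0).\label{rhok}
\end{align}
The functions $\varrho$ and $\varrho_k$ are continuous and depend only on $d$ and $L$. Replacing $(j,y)$ by $(j-1,\mu y)$ shows that
\begin{equation}\label{scaling}
\varrho(\mu y)=\mu^{\gamma-1}\varrho(y),\qquad\varrho_{k+1}(\mu y)=\mu^{\gamma-1}\varrho_k(y).
\end{equation}

Next we show that $\varrho>0$. The function $\chi(W(z))$ is the Laplace transform of a positive measure, namely a sum over paths of convolutions of the $\pi_k$. By Fourier inversion this measure is $\varrho(y)\,dy$. Keeping only the paths through $m$ distinct sites, we find
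\[
\varrho(y)\,dy\ge c_m\,\pi_1^{*m}(dy),\qquad c_m>0,\quad m\ge1 .
\]
Thus $\pi_1$ has a locally bounded density $f\not\equiv0$. The function $f*f$ is continuous and is positive on some interval $(a,b)$. Hence $\varrho>0$ on each $(ma,mb)$. These intervals cover a half-line, and (\ref{scaling}) gives $\varrho>0$ everywhere. Statement (2) follows from (\ref{rho}), with $\mathcal A(y)=y^{1-\gamma}\varrho(y)$.

The remaining bounds of Proposition \ref{bounds}, inserted in (\ref{inversion}), give for large $j$
\begin{equation}\label{tail}
P(T,\calG\setminus\calG_{j+k})\le CL^{-2k}c_T\qquad(k\ge0).
\end{equation}
For $k\le0$ they give
\[
\varrho_k(y)\le C\int\min\{L^{2k},|z|^{-\gamma}\}\,|dz|\le C(L^2/\mu)^k .
\]
So $\varrho_k/\varrho$ increases from $0$ to $1$ as $k$ runs through $\mathbb Z$. Together with (\ref{rho}) and (\ref{rhok}) this proves (3). By (\ref{tail}) the moments of order $\alpha<2$ converge, uniformly in $y$. This proves (1), with
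\[
\mathcal B_\alpha(y)^\alpha=y^{-\alpha\nu}\sum_{k\in\mathbb Z}L^{\alpha k}\,\frac{\varrho_k(y)-\varrho_{k-1}(y)}{\varrho(y)} .
\]
The series converges locally uniformly and has a positive sum. The invariance of $\mathcal B_\alpha$ under $y\mapsto\mu y$ follows from (\ref{scaling}). \qed

\section{The Recursion and its Fixed Point}

In this section $V\in\calC$ and $F=e^{-V}$. A hat denotes the result of one step of (\ref{RV}), and a subscript $j$ the result of $j$ steps. Both $F$ and $F'$ decay exponentially. The map $\calR$ is monotone, and for $a>0$
\begin{equation}\label{slope}
V\ge a\tau-C\quad\Longrightarrow\quad\hat V\ge\frac{L^2a}{1+tL^2a}\,\tau-nC .
\end{equation}
Under iteration the slope on the right tends to $1$.

\subsection{A matrix representation}

The following identities come directly from (\ref{Q}):
\begin{equation}\label{Qid}
(Q_m\phi)'=Q_{m+1}\phi',\qquad Q_{m+1}\phi=Q_m\phi+t(Q_m\phi)',\qquad Q_0[\tau\phi]=\tau Q_2\phi .
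\end{equation}
Let $\xi$ denote a vector or matrix of independent centred complex Gaussians, each with $E|\cdot|^2=1$. For $x\in\CC^m$ with $m\ge1$ we have $Q_m\phi(|x|^2)=E\phi(|x+\sqrt t\,\xi|^2)$.

For $X\in\CC^{2\times m}$ let $\tau_1\le\tau_2$ be the eigenvalues of $XX^*$, so that $|X|^2=\tau_1+\tau_2$. If $\phi,\psi$ are bounded and have bounded continuous derivatives, put
\[
[\phi,\psi](X)=\frac{\phi(\tau_1)\psi(\tau_2)-\phi(\tau_2)\psi(\tau_1)}{\tau_2-\tau_1},
\]
extended by continuity. Let $m\ge2$. K\"onig and O'Connell \cite{KO} proved that when $X$ performs Brownian motion, $(\tau_1,\tau_2)$ is the Doob transform by $\tau_2-\tau_1$ of two independent squared Bessel processes of dimension $2(m-1)$, killed when they meet. By the Karlin--McGregor determinant formula, this means that
\begin{equation}\label{KO}
E\,[\phi,\psi](X+\sqrt t\,\xi)=[Q_{m-1}\phi,\,Q_{m-1}\psi](X).
\end{equation}
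Define $\sF(X)=e^{-\tr V(XX^*)}$. For functions $\Theta$ on matrices of any fixed size, define
\begin{equation}\label{T}
\sT\Theta(X)=E\big[(\sF^{n-1}\Theta)(X')\big],\qquad X'=(X+\sqrt t\,\xi)/\sqrt s .
\end{equation}

The derivative of $\calR$ at $V$ is the positive operator
\[
\calL h=nQ_0[(F^nh)(\cdot/s)]/\hat F .
\]
Let $h,\tilde h$ be perturbations vanishing at $0$, such that $H=Fh/\tau$ and $\tilde H=F\tilde h/\tau$ are bounded with bounded continuous derivatives. We evolve them by $\calL$. We regard $H$ as the function $H(|Y|^2)$ of a column $Y\in\CC^{2\times1}$, and we set
\[
\Psi=[F',F]\ \mbox{ on }\CC^{2\times2},\qquad\Phi=[H,\tilde H]\ \mbox{ on }\CC^{2\times3}.
\]
Explicitly,
\begin{equation}\label{Psi}
\Psi(X)=\sF(X)\,\frac{V'(\tau_2)-V'(\tau_1)}{\tau_2-\tau_1},\qquad\Psi(\sqrt\tau I)=F(\tau)^2V''(\tau).
\end{equation}

\begin{lemma}\label{rep}
We have
\[
\hat H=L^2\,\sT H,\qquad\hat\Psi=L^{4-d}\,\sT\Psi,\qquad\hat\Phi=L^{6-d}\,\sT\Phi .
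\]
Moreover $\hat V\in\calC$ and $\hat V''>0$.
\end{lemma}

{\em Proof.} The last identity in (\ref{Qid}) gives $\hat H=L^2Q_2[(F^{n-1}H)(\cdot/s)]$. This is the first formula. It also shows that $\hat H$ and $\hat H'$ are bounded. For any $\phi,\psi$,
\[
(\sF^{n-1}[\phi,\psi])(X/\sqrt s)=s\,\big[(F^{n-1}\phi)(\cdot/s),\,(F^{n-1}\psi)(\cdot/s)\big](X).
\]
So (\ref{KO}) with $m=3$ gives $\sT\Phi=sL^{-4}\hat\Phi$. The first two identities in (\ref{Qid}) give
\begin{equation}\label{Q1}
Q_1[(F^{n-1}F')(\cdot/s)]=L^{-2}\hat F',\qquad Q_1[F^n(\cdot/s)]=\hat F+t\hat F' .
\end{equation}
Since $[\hat F',\hat F']=0$, (\ref{KO}) with $m=2$ gives $\sT\Psi=sL^{-2}\hat\Psi$.

Now $\Psi$ is continuous, nonnegative and not identically zero. Hence $\hat\Psi>0$, and so $\hat V''>0$. By (\ref{slope}), $\hat V'$ is eventually positive. To bound $\hat V''$, put $\varphi(\sigma)=e^{-\sigma/t}F(\sigma/s)^n$. Then (\ref{Q}) reads
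\begin{equation}\label{series}
e^{\tau/t}\hat F(\tau)=\sum_{k\ge0}d_k\tau^k,\qquad d_0=1,\qquad d_k=\frac{t^{-2k}}{k!\,(k-1)!}\int_0^\infty\sigma^{k-1}\varphi(\sigma)\,d\sigma .
\end{equation}
If $K$ has law proportional to $d_k\tau^k$, then
\begin{equation}\label{var}
\tau^2\hat V''=EK-\operatorname{Var}K\le EK=\tau\big(t^{-1}-\hat V'(\tau)\big)\le\tau d_1 .
\end{equation}
So $\hat V''$ is bounded. \qed

The next lemma is Rotfel'd's inequality \cite{R}, with a remainder in one case. We write $(X,Y)$ for the matrix formed by placing $X$ and $Y$ side by side.

\begin{lemma}\label{rotfeld}
For matrices $X,Y$ with two rows, $\sF(X,Y)\le\sF(X)\sF(Y)$. If $XX^*\ge I$ and $Y$ is a column with $|Y|\ge1$, then
\[
\sF(X,Y)\le e^{-\iota}\,\sF(X)\sF(Y),\qquad\iota=\int_0^1\sigma V''(\sigma)\,d\sigma .
\]
\end{lemma}

{\em Proof.} Put $M=XX^*$ and $N=YY^*$. Since $V(\tau)=V'(0)\tau+\int_0^\infty(\tau-\sigma)_+V''(\sigma)\,d\sigma$, it is enough to study
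\[
\tr(M+N-\sigma)_+-\tr(M-\sigma)_+-\tr(N-\sigma)_+ .
\]
Here $\tr(M-\sigma)_+$ is the maximum of $\tr\Pi(M-\sigma)$ over orthogonal projections $\Pi$. Test $M+N$ with the projection onto the sum of the optimal subspaces for $M$ and $N$. Its rank is at most the sum of their dimensions, so the displayed quantity is nonnegative. Under the additional hypotheses it equals $\sigma$ for $0\le\sigma\le1$. \qed

Call a nonnegative function $\Theta$ on $\CC^{2\times m}$ {\em regular} if $e^{|X|^2/t}\Theta(X)$ is a nondecreasing function of the singular values of $X$. For $j\ge1$ the function $\sF_j$ is regular, by (\ref{series}). So are $\Psi_j$ and, if $h\ge0$, $H_j$. Indeed, for $\Theta\ge0$, (\ref{T}) shows that $e^{|X|^2/t}\sT\Theta(X)$ is a mixture of exponentials of linear forms, and hence is convex. A convex function of $X$ which depends only on the singular values is convex and even in each of them, and so is nondecreasing in each.

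\subsection{A priori bounds and contraction}

Put
\[
y_j=t^{-1}-V_j'(0),\qquad b_j=V_j''(0)=\Psi_j(0).
\]
By (\ref{series}), $y_{j+1}=t^{-2}\int\varphi_j$. For $j\ge1$, (\ref{series}) and convexity give
\begin{equation}\label{basic}
1+y_j\tau\le e^{\tau/t}F_j\le e^{y_j\tau},\qquad0<t^{-1}-V_j'\le y_j,\qquad b_j\le y_j^2 .
\end{equation}
The first inequality implies $y_{j+1}\ge cy_j^2$ for $j\ge1$. So there is $\bar y=\bar y(d,L)>1/t$ such that
\begin{equation}\label{up}
j\ge1,\ y_j>\bar y\quad\Longrightarrow\quad y_{j+1}\ge2y_j .
\end{equation}
If $y_j\le1/t$, then $V_j\ge0$ and $V_j\not\equiv0$. Hence
\begin{equation}\label{down}
y_j\le1/t\quad\Longrightarrow\quad y_{j+1}<1/t .
\end{equation}
Call $V$ {\em tame} if $y_j\le\bar y$ for all $j\ge1$. Thus $V$ is critical if and only if it is tame and $y_j\ge1/t$ for all $j$. If $y_J=1/t$ for some $J$, then $V$ is tame and $V_j'(0)\le0$ for $j\le J$.

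Critical potentials exist. In the family $\tau^2+\beta\tau$, the conditions ``$y_j<1/t$ for some $j$'' and ``$y_j>\bar y$ for some $j\ge1$'' define nonempty open sets of $\beta\in\mathbb R$. They are disjoint by (\ref{up}) and (\ref{down}), so they do not cover $\mathbb R$.

The function $\varphi_j$ is log-concave and $\varphi_j(0)=1$. It therefore crosses the function $e^{-\sigma/M}$ with the same integral only once, from above. For tame $V$ it follows that
\begin{equation}\label{moments}
\int_0^\infty\sigma^k\varphi_j(\sigma)\,d\sigma\le k!\,(t^2\bar y)^{k+1}.
\end{equation}

\begin{lemma}\label{contract}
Let $h\ge0$, and suppose that
\begin{equation}\label{D}
|\Phi_j(X,Y)|\le D\,\Psi_j(X)H_j(Y)\qquad(X\in\CC^{2\times2},\ Y\in\CC^{2\times1}).
\end{equation}
Then (\ref{D}) holds with $j+1$ in place of $j$. If also $V$ is tame, $j\ge1$ and $b_j\ge b>0$, then it holds for $j+1$ with $D$ replaced by $\vartheta_0D$, where $\vartheta_0=\vartheta_0(b,d,L)<1$.
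\end{lemma}

{\em Proof.} Since $L^{6-d}=L^{4-d}L^2$, Lemma \ref{rep} gives
\[
|\Phi_{j+1}(X,Y)|\le D\,\Psi_{j+1}(X)H_{j+1}(Y)\ \tilde E\bigg[\Big(\frac{\sF_j(X',Y')}{\sF_j(X')\sF_j(Y')}\Big)^{n-1}\bigg].
\]
Under $\tilde E$ the matrices $X'$ and $Y'$ are independent. They have the Gaussian laws of (\ref{T}), reweighted by $\sF_j^{n-1}\Psi_j$ and $\sF_j^{n-1}H_j$ respectively. By Lemma \ref{rotfeld} the expectation is at most $1$.

Now let $j\ge1$. The average of $e^{2\sqrt s\re\tr(X^*UX'U')/t}$ over unitary $U,U'$ is a convex function of $X'$, so it is nondecreasing in the singular values of $X'$. By regularity, the eigenvalues of $X'X'^*$ therefore have a density of the form
\[
(\tau_2-\tau_1)^2\,e^{-(n+s)(\tau_1+\tau_2)/t}\times(\mbox{a nondecreasing function of }\tau_1,\tau_2).
\]
Translating both eigenvalues by $1$ shows that $X'X'^*\ge I$ with probability at least $e^{-2(n+s)/t}$. In the same way $|Y'|^2$ has density $\tau e^{-(n+s)\tau/t}$ times a nondecreasing function, so $|Y'|\ge1$ with probability at least $e^{-(n+s)/t}$. These bounds do not depend on $X$ or $Y$.

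Finally, regularity, (\ref{Psi}) and (\ref{basic}) give $V_j''(\tau)\ge b_je^{-2\bar y\tau}$. Hence $\iota\ge\frac12be^{-2\bar y}$. By Lemma \ref{rotfeld} we may take $\vartheta_0=1-e^{-3(n+s)/t}(1-e^{-be^{-2\bar y}/2})$. \qed

To use this lemma we must keep the trajectory away from the Gaussian fixed point. This is the only place where we need $d<4$. Call a family in $\calC$ {\em uniform} if there are $\Lambda<\infty$ and a continuous $q\ge0$, $q\not\equiv0$, such that all its members satisfy
\[
q\le V''\le\Lambda,\qquad V\ge\tau/\Lambda-\Lambda .
\]

\begin{lemma}\label{coupling}
There are $b,R,\epsilon>0$, depending only on $d$ and $L$, with the following properties. For each uniform family there is $j_0$ such that every tame member with $y_J\ge1/t$ satisfies $b_j\ge b$ for $j_0\le j\le J$. If $V$ is critical, then $V_j(R)\ge\epsilon$ for infinitely many $j$.
\end{lemma}

{\em Proof.} By (\ref{down}), $V_j'(0)\le0$ for $j\le J$. We first show that, for any $R,\epsilon>0$ and $1\le j\le J$,
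\begin{equation}\label{kick}
V_j(R)\ge\epsilon\quad\Longrightarrow\quad b_{j+1}\ge c(R,\epsilon,d,L).
\end{equation}
The hypothesis gives $V_j''(\tau)\ge2\epsilon/R^2$ for some $\tau\le R$. By (\ref{Psi}), (\ref{basic}) and regularity, $\Psi_j(X)\ge2\epsilon R^{-2}e^{-|X|^2/t}$ whenever $XX^*\ge RI$. Also $\sF_j(X)\ge e^{-|X|^2/t}$. Now use $b_{j+1}=L^{4-d}\sT\Psi_j(0)$.

{\em The case $d\ge2$.} Let $\zeta$ be the principal Dirichlet eigenfunction of the ball $|X|^2<R$ in $\CC^{2\times2}$, with $\zeta(0)=1$, extended by zero. It is radially decreasing and $s\ge1$. Comparison with Brownian motion killed on leaving the ball gives
\[
E\zeta(X')\ge E\zeta(X+\sqrt t\,\xi)\ge e^{-C/R}\zeta(X),
\]
with an absolute constant $C$. Since $d<4$, we can fix $R$ and $\epsilon$ so that $r=L^{4-d}e^{-C/R-2n\epsilon}>1$.

Let $a_j$ be the infimum of $\Psi_j/\zeta$ over the ball. Regularity gives $e^{-R/t}b_j\le a_j\le b_j$ for $j\ge1$. If $V_j(R)<\epsilon$, then $V_j\le\epsilon$ on $[0,R]$ by convexity, and Lemma \ref{rep} gives $a_{j+1}\ge ra_j$. Together with (\ref{kick}) this yields
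\[
a_{j+1}\ge\min\{ra_j,c\}\qquad(1\le j\le J).
\]
Since $V\le\Lambda\tau^2$ and $V''\ge q$, the number $b_1=L^{4-d}\sT\Psi(0)$ is bounded below over the family. This proves the first assertion. The second holds because otherwise $a_j\to\infty$, whereas $a_j\le\bar y^2$.

{\em The case $d<2$.} Now $s<1$. Under the Markov kernel $Q_0(\tau,d\sigma)$, the variable $\sigma$ has mean $\tau$ and variance $2t\tau$. We claim that $V_j>-M$ for all $j\ge1$, if $M=M(d,L)$ is large.

Suppose that $V_j(\tau_0)\le-M$. Then $\tau_0\ge M/\bar y$ by (\ref{basic}), and $V_j\le-\frac34M$ on $[\frac34\tau_0,\tau_0]$ by convexity. Starting from $\tau=\frac78s\tau_0$, Chebyshev's inequality puts $\sigma/s$ in this interval with probability at least $\frac12$. Hence
\[
V_{j+1}(\tfrac78s\tau_0)\le-\tfrac32M+\log2\le-M .
\]
Repeating this step drives $\tau_0$ to zero, which contradicts $\tau_0\ge M/\bar y$. The claim follows.

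Let $\rho_j>0$ solve $V_j(\rho_j)=1$, so that $V_j\ge1$ on $[\rho_j,\infty)$. For $\rho\ge\rho_j$, Chebyshev's inequality gives
\[
F_{j+1}(\sqrt s\,\rho)\le e^{-n}+e^{nM}\,C/\rho .
\]
The right side is at most $e^{-1}$ when $\rho\ge R$, for a suitable $R=R(d,L)$. Thus $\rho_{j+1}\le\sqrt s\max\{\rho_j,R\}$. By (\ref{slope}), $\rho_1$ is bounded over the family. So $V_j(R)\ge1$ for all $j$ beyond a bound depending only on the family. Both assertions follow, with $\epsilon=1$, from (\ref{kick}). \qed

We also need to follow the unstable direction. From now on $h_0(\tau)=\tau$ and $m_j=h_j'(0)$. Thus $m_j$ is the derivative of $-y_j$ when $V$ is replaced by $V+\beta\tau$. For any perturbation $f$ at step $j$,
\begin{equation}\label{atzero}
(\calL f)'(0)=\frac n{t^2}\int_0^\infty\varphi_j(\sigma)f(\sigma/s)\,d\sigma .
\end{equation}
In particular $m_j>0$.

\begin{lemma}\label{growth}
Let $V$ be tame, with $y_J\ge1/t$. The following hold with constants independent of $V$.
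\begin{itemize}
\item[(1)] $0\le h_j\le C^j\tau$.
\item[(2)] For $j\ge1$ and $R<\infty$, $\sup_{[0,R]}h_j\le C_R\,m_{j+1}$.
\item[(3)] $m_j\le\bar y\,m_i$ for $1\le j\le i\le J$.
\item[(4)] $b_j\le n^{-j}m_j^2\sup V''$.
\end{itemize}
\end{lemma}

{\em Proof.} By (\ref{Qid}), $Q_2[F^n(\cdot/s)]=\hat F+2t\hat F'+t^2\hat F''$. Therefore
\[
\calL\tau=L^2\tau\big((1-t\hat V')^2-t^2\hat V''\big)\le L^2t^2\bar y^2\,\tau
\]
at every step, which gives (1).

Suppose that $h_{j-1}$ is nonnegative and nondecreasing. As in (\ref{series}), $h_j=\sum c_k\tau^k/\sum d_k\tau^k$ with $c_0=0$. For $k\ge1$, the ratio $c_k/d_k$ is the mean of $nh_{j-1}(\sigma/s)$ under the density proportional to $\sigma^{k-1}\varphi_{j-1}(\sigma)$. It is therefore nondecreasing in $k$, and so $h_j$ is nondecreasing. Statement (2) now follows from (\ref{atzero}) and $F_j\ge e^{-\tau/t}$.

Since $c_k/d_k\ge c_1/d_1=m_j/y_j$ for $k\ge1$, we also have
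\[
h_j\ge\frac{m_j}{y_j}\big(1-e^{-\tau/t}/F_j\big)\ge\frac{m_j}{y_j}\,\psi_j,\qquad\psi_j=1-e^{-\tau}/F_j .
\]
The inequality $n(1-x)\ge1-x^n$ for $x\ge0$, and the identity $Q_0[e^{-L^2\tau}]=e^{-\tau}$, show that $\calL\psi_j\ge\psi_{j+1}$. Hence $h_i\ge(m_j/y_j)\psi_i$ for $i\ge j$. As $\psi_i'(0)=1-V_i'(0)\ge1$ for $i\le J$, we get (3).

For (4), split $X$ into its columns $Y_1,Y_2$. Since $H_0=F$, Lemma \ref{rotfeld} gives $\Psi_0(Y_1,Y_2)\le(\sup V'')H_0(Y_1)H_0(Y_2)$. By Lemmas \ref{rep} and \ref{rotfeld} this bound propagates, and gains a factor $L^{4-d}L^{-4}=n^{-1}$ at each step. Evaluate it at $X=0$. \qed

\begin{corollary}\label{unique}
If $V$ and $V+\beta\tau$ are both critical elements of $\calC$, then $\beta=0$.
\end{corollary}

{\em Proof.} By monotonicity the potentials on the segment between them are critical, and they form a uniform family. Lemmas \ref{coupling} and \ref{growth}(4) give $m_j\ge cn^{j/2}$ on the segment for large $j$. So the two values of $y_j$ differ by at least $c|\beta|n^{j/2}$. But both are bounded. \qed

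\subsection{Convergence to the fixed point}

{\em Proof of Theorem \ref{fixed}.} Let $V\in\calC$ be critical. We join it to a quadratic potential through the family
\[
V^{\theta,\beta}=(1-\theta)V+\theta\tau^2+\beta\tau,\qquad0\le\theta\le1 .
\]
On the set where $V^{\theta,\beta}\in\calC$, the function $e^{-V^{\theta,\beta}}$ and its derivatives in $\theta$ and $\beta$ are bounded in $\tau$, locally uniformly in the parameters. So we may differentiate under the integrals. The $\beta$-derivative of $V_j^{\theta,\beta}$ is $h_j$. Its $\theta$-derivative is $\tilde h_j$, where $\tilde h_0=\tau^2-V$.

Fix $J\ge1$. The function $y_J$ has negative $\beta$-derivative, and it is less than $1/t$ for large $\beta$. If $\theta>0$, it tends to infinity as $\beta\to-\infty$. If $\theta=0$, it is at least $1/t$ at $\beta=0$. So the equation $y_J=1/t$ has a unique solution $\beta_J(\theta)$. This is continuous on $[0,1]$ and $C^1$ on $(0,1)$. The numbers $\beta_J(0)\ge0$ decrease with $J$, by (\ref{down}). Their limit gives a critical potential, so $\beta_J(0)\to0$ by Corollary \ref{unique}.

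{\em The potentials $U=V^{\theta,\beta_J(\theta)}$, for all $\theta$ and $J$, form a uniform family.} They are tame. Their second derivatives are uniformly bounded and are at least $\min\{V'',2\}$. It remains to find a linear lower bound.

Choose $a>0$ with $V'(\tau)>2a$ for large $\tau$. The potential $V-a\tau$ has $y_j\ge1/t$ for all $j$, and it is not critical, so it is not tame. By continuity, $V^{\theta,-a}$ is not tame for $\theta\le\theta_0$, where $0<\theta_0\le\frac14$. For these $\theta$ we get $\beta_J(\theta)>-a$, and hence $U\ge a\tau/2-C$. For $\theta\ge\theta_0$, the bounds $y_1\le\bar y$ and $U\le U'(0)\tau+C\tau^2$ force $U'(0)\ge-C$. Hence $U\ge\theta_0\tau^2-C\tau$. This proves uniformity.

In the following estimates all quantities refer to the trajectory of $U$, with $\theta>0$ and $1\le j\le J$. The constants do not depend on $\theta$, $j$ or $J$. Put
\[
\eta_j=\tilde h_j'(0)/m_j,\qquad f_j=\tilde h_j-\eta_jh_j .
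\]
At the matrix with columns $0$, $(0,\sqrt\tau)$ and $0$ we have
\begin{equation}\label{Phif}
\Phi_j=m_jF_j(\tau)f_j(\tau)/\tau^2 .
\end{equation}
Initially $\Phi_0$ is $\sF_0$ times a divided difference of $\tilde h_0/\tau$. Since $\tilde h_0''$ is bounded, $|\Phi_0|\le C\sF_0$. Also $\Psi_0\ge2\theta\sF_0$ and $H_0=\sF_0$. By Lemma \ref{rotfeld}, (\ref{D}) holds for $j=0$ with $D=C/\theta$. By Lemmas \ref{contract} and \ref{coupling} it holds for $j\le J$ with $D=C\vartheta_0^j/\theta$, where $\vartheta_0$ depends only on $d$ and $L$. Using (\ref{Phif}), (\ref{Psi}) and (\ref{basic}), we obtain
\[
|f_j(\tau)|\le C\theta^{-1}\vartheta_0^j\,\tau\big(U_j'(\tau)-U_j'(0)\big)\le C\theta^{-1}\vartheta_0^j\,\tau .
\]

For very small $\theta$ we use a cruder bound. Splitting into three columns, as in Lemma \ref{growth}(4), gives
\[
|\Phi_j(Y_1,Y_2,Y_3)|\le Cn^{-j}H_j(Y_1)H_j(Y_2)H_j(Y_3).
\]
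By (\ref{Phif}) and Lemma \ref{growth}(1), this implies $|f_j|\le Cm_j\tau h_j\le C^j\tau^2$. Altogether,
\begin{equation}\label{E}
|f_j(\tau)|\le E_j(\theta)(\tau+\tau^2),\qquad E_j(\theta)=\min\{C\theta^{-1}\vartheta_0^j,\ C^j\},
\end{equation}
and $\int_0^1E_j(\theta)\,d\theta\le Cj\vartheta_0^j$.

Now $(\calL f_i)'(0)=(\eta_{i+1}-\eta_i)m_{i+1}$. So (\ref{atzero}), (\ref{moments}) and (\ref{E}) give
\[
|\eta_{i+1}-\eta_i|\le CE_i/m_{i+1}\qquad(1\le i<J).
\]
Since $\beta_J'(\theta)=-\eta_J$, we have
\[
\frac d{d\theta}U_j=\tilde h_j-\eta_Jh_j=f_j-(\eta_J-\eta_j)h_j .
\]
By Lemma \ref{growth}(2) and (3), $h_j\le C_Rm_{i+1}$ on $[0,R]$ for $j\le i<J$. Hence the derivative is at most $C_R\sum_{i\ge j}E_i$ on $[0,R]$. Integrating over $\theta$ yields
\[
\sup_{[0,R]}\big|\calR^j(V+\beta_J(0)\tau)-\calR^j(\tau^2+\beta_J(1)\tau)\big|\le C_R\,j\vartheta_0^j .
\]
The second potential does not depend on $V$. Apply this bound to two critical potentials $V$ and $\tilde V$, and let $J\to\infty$. We conclude that
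\begin{equation}\label{together}
\sup_{[0,R]}|V_j-\tilde V_j|\le C(V,\tilde V,R)\,j\vartheta_0^j .
\end{equation}
Taking $\tilde V=\calR V$ shows that $V_j$ converges to a limit $V_*$ at any rate $\vartheta\in(\vartheta_0,1)$. By (\ref{together}) the limit does not depend on $V$.

It remains to check the properties of $V_*$. The functions $e^{\tau/t}F_j$ have nonnegative Taylor coefficients and are bounded by $e^{\bar y|\tau|}$. So they converge locally uniformly in $\CC$. By (\ref{moments}) we can pass to the limit in (\ref{series}), and we find $\calR V_*=V_*$. The limit is convex, and $V_*''$ is bounded by (\ref{var}). Lemma \ref{coupling} gives $V_*''(0)\ge b$ and $V_*(R)\ge\epsilon$ for the $R$ of that lemma. So $V_*\in\calC$, and it is critical. Any other critical fixed point equals $V_*$ by (\ref{together}). \qed

\section{The Linearization and the Unstable Curve}

{\em Proof of Proposition \ref{linear}.} (1) We first check that $V_{Z(\beta)}\in\calC$ for real $\beta$. In the continuous model, $F_{Z(\beta)}$ is the image of $e^{-\lambda\tau^2-\beta\tau}$ under (\ref{Q}) with $m=0$ and $t=1$. The proof of Lemma \ref{rep} applies with $n=s=t=1$, and with $L^2=n/s=1$. In the discrete model, $g_Z'/g_Z$ is the mean of $e^{-\beta-\lambda K}$, where $K$ has law proportional to $Z_k\tau^k/k!$ and $Z_0=1$. This mean decreases to zero as $\tau$ increases. The second derivative of the potential is bounded as in (\ref{var}).

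We have $V_Z'(0)=1-Z_1$ and $(\calR Z)_1\ge L^{-2}Z_1$. As $\beta$ increases through $\mathbb R$, $Z_1(\beta)$ decreases from $\infty$ to $0$. The connectedness argument following (\ref{down}) therefore provides $\beta^c$ for which $V=V_{Z(\beta^c)}$ is critical.

By (\ref{slope}), $\lim_{\tau\to\infty}V_*'(\tau)\ge1$. By Theorem \ref{fixed} and convexity, there is $R$ such that $V_j'(R)>\frac34$ for all large $j$. Hence $g_j=g_{Z^{(j)}}$ satisfies $g_j(\tau)\le Ce^{\tau/4}$ for $\tau\ge0$. Taking $\tau=4k$ gives
\[
Z^{(j)}_k\le C\,k!\,e^k(4k)^{-k}\le C3^{-k}.
\]
The same bound holds for the finitely many remaining $j$, by (\ref{Zbeta}) and (\ref{expo}). Thus $V_*=V_{Z^*}$, where $Z^*_k=\lim_jZ_k^{(j)}$.

The entire functions $g_j-g_{Z^*}$ are uniformly bounded on $|\tau|\le3$ and are $O(\vartheta^j)$ on $[0,1]$. By the two-constants theorem they are $O(\vartheta_1^j)$ on $|\tau|=2$, for some $\vartheta_1<1$. Hence $|Z^{(j)}_k-Z^*_k|\le Ck!\,2^{-k}\vartheta_1^j$. We use this for $k\le\sqrt j$, and the bound $C3^{-k}$ for larger $k$. The result is $\|Z^{(j)}-Z^*\|\le Ce^{-c\sqrt j}$.

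(2) The function $g_{Z^*}$ is not constant, since $Z_1^*\ge1$. It is not a polynomial, since $\calR$ multiplies degrees by $n$. So (\ref{RZ}) shows that every matrix entry of $A$ is positive. We use Jentzsch's theorem in the following form \cite[Theorems V.5.2 and V.6.6]{Sch}. For a compact operator on $\ell^1$ with positive entries, the spectral radius $\mu$ is an algebraically simple eigenvalue, with strictly positive right and left eigenvectors $\bv$ and $\ell$, and the rest of the spectrum has smaller modulus. We normalize so that $\ell(\bv)=1$.

Euler's identity, applied to each homogeneous part of $\calR$, gives $AZ^*\le nZ^*$. The inequality is strict in the first component, because of the linear term $L^{-2}Z_1$. Applying $\ell$ gives $\mu<n$.

For the other bounds, take $V=V_*$ in (\ref{T}), and put $w(X)=e^{(1-s)|X|^2/2t}\,\sF(X)^{(n-1)/2}$. We have $(1-s)/t<n-1$ and $V_*'(\infty)\ge1$, so $w$ has Gaussian decay. On $\CC^{a\times m}$ the operator $S=w\sT w^{-1}$ has the positive symmetric kernel
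\[
\Big(\frac s{\pi t}\Big)^{am}\big(\sF(X)\sF(X')\big)^{\frac{n-1}2}\exp\Big(-\frac{(1+s)(|X|^2+|X'|^2)-4\sqrt s\re\tr X^*X'}{2t}\Big).
\]
The exponential is at most $1$, so $S$ is Hilbert--Schmidt on $L^2$. Let $N_{a\times m}$ be its norm. By the Perron--Frobenius theorem, a bounded positive eigenfunction of $\sT$ has eigenvalue $N_{a\times m}$. Every bounded eigenfunction has an eigenvalue of at most this modulus.

For $v\in\BB$ put $H_v=e^{-\tau}\sum_kv_k\tau^{k-1}/k!$. Differentiating Proposition \ref{rg}(3) gives $H_{Av}=L^2\sT H_v$. We thus know three positive eigenfunctions. They are $F+F'=e^{-\tau}g'_{Z^*}$ on $\CC^{1\times1}$, by (\ref{Q1}); $H_{\bv}$ on $\CC^{2\times1}$; and $\Psi$ on $\CC^{2\times2}$, by Lemma \ref{rep}. They give
\[
N_{1\times1}=1,\qquad N_{2\times1}=\mu L^{-2},\qquad N_{2\times2}=L^{d-4}.
\]
Now split a column into its two entries, a $2\times2$ matrix into its two columns, and a $2\times3$ matrix into a $2\times2$ matrix and a column. In each case the kernel of $S$ is at most the product of the kernels for the two parts, by convexity of $V_*$ or by Lemma \ref{rotfeld}. Since $V_*''>0$, the inequality is strict on an open set. (In the second case, take the two columns nearly equal.) Testing with the positive top eigenfunction of $S$, we obtain
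\[
N_{2\times1}<N_{1\times1}^2,\qquad N_{2\times2}<N_{2\times1}^2,\qquad N_{2\times3}<N_{2\times2}N_{2\times1}.
\]
The first inequality says that $\mu<L^2$, and the second that $\mu>L^{d/2}$. Finally, suppose that $Av=\mu'v$ with $v\ne0$ and $\mu'\ne\mu$. As in Lemma \ref{rep}, $[H_{\bv},H_v]$ is a nonzero bounded eigenfunction of $\sT$ on $\CC^{2\times3}$, with eigenvalue $\mu\mu'L^{d-6}$. The third inequality then gives $|\mu'|<1$.

(3) We know that $\mu^{-m}A^m\to\bv\otimes\ell$ in norm, and that $\sum_j\|A_j-A\|<\infty$. Apply Gronwall's inequality to
\begin{equation}\label{duhamel}
A_{i+m-1}\cdots A_i=A^m+\sum_{k=0}^{m-1}A^{m-k-1}(A_{i+k}-A)A_{i+k-1}\cdots A_i .
\end{equation}
This gives the stated bound. \qed

{\em Proof of Proposition \ref{unstable}.} Dominated convergence in (\ref{duhamel}) shows that
\[
\mu^{-m}A_{i+m-1}\cdots A_i\to\bv\otimes\ell_i\qquad(m\to\infty).
\]
The functionals $\ell_i$ are nonnegative, they satisfy $\ell_i=\mu^{-1}\ell_{i+1}A_i$, and they tend to $\ell$ as $i\to\infty$. So $\ell_i(\be)>0$ for large $i$. Since $A_i\be\ge L^{-2}\be$, it is positive for all $i$.

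The nonlinear remainder in one step is quadratic, and $\mu>1$. By induction on $m$, using Proposition \ref{linear}(3), there is therefore $\epsilon>0$ such that
\begin{equation}\label{quad}
\big\|\calR^mZ-Z^{(i+m)}-A_{i+m-1}\cdots A_i(Z-Z^{(i)})\big\|\le C\mu^{2m}\|Z-Z^{(i)}\|^2
\end{equation}
whenever $\|Z-Z^{(i)}\|\le\epsilon\mu^{-m}$. All of this applies equally to the constant trajectory $Z^*$, for which $\ell_i=\ell$. In particular, by Cauchy's estimate, $\calR^m$ has Lipschitz constant at most $C\mu^m$ on the ball of radius $\frac12\epsilon\mu^{-m}$ about $Z^*$.

Let $\mathcal Z(u)$ be an entire family in $\BB$ with $\mathcal Z(0)=Z^{(i)}$ or $Z^*$. Suppose that $v=-\mathcal Z'(0)$ is nonnegative and that $v_1>0$. Put
\[
\kappa=\ell_i(v)>0,\qquad W^{(j)}(z)=\calR^j\mathcal Z\big(z/(\kappa\mu^j)\big).
\]
By (\ref{quad}), uniformly for $z$ in a small disc,
\[
W^{(j)}(z)=Z^*-z\bv+O(|z|^2)+o(1)\qquad(j\to\infty).
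\]
Since $W^{(j)}(z)=\calR^mW^{(j-m)}(z\mu^{-m})$, the Lipschitz bound gives, on a smaller disc,
\[
\limsup_{j\to\infty}\,\sup_z\big\|W^{(j)}(z)-\calR^m(Z^*-z\mu^{-m}\bv)\big\|\le C\mu^{-m}.
\]
Hence $W^{(j)}$ converges uniformly on that disc to
\[
W(z)=\lim_{m\to\infty}\calR^m(Z^*-z\mu^{-m}\bv).
\]
This limit does not depend on the family, and $W'(0)=-\bv$. The identity $W^{(j+1)}(\mu z)=\calR W^{(j)}(z)$ extends the convergence to every disc, and gives the functional equation. Taking $\mathcal Z(u)=Z(\beta^c+u)$ proves (1).

By (1), $W(x)$ is nonnegative and decreasing for real $x$, and its potential is convex. As $x\to+\infty$ it converges in $\BB$ to a fixed point $\bar Z$, with $0\le\bar Z\le Z^*$ and $\bar Z_1<Z_1^*$. The potential $\bar V$ of $\bar Z$ is convex, and $\bar V\ge V_*$.

Suppose that $\bar V'(0)\le0$. Then $\bar V$ is not linear, because it tends to infinity, and $\bar V''$ is bounded as in (\ref{var}). So $\bar V$ is a critical fixed point in $\calC$ different from $V_*$, contrary to Theorem \ref{fixed}. Therefore $\bar V'(0)>0$. Iterating (\ref{slope}) with $C=0$ gives $\bar V\ge\tau$, which means that $\bar Z=0$. This proves (2).

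For (3), use the family $\mathcal Z(u)=Z-u\be$. For each $x>0$ and all large $m$, monotonicity gives
\[
0\le\calR^m(Z-c\be)\le\calR^m\big(Z-x\be/(\kappa\mu^m)\big).
\]
The right side tends to $W(x)$. Now let $x\to\infty$ and use (2). \qed

\begin{thebibliography}{KW95}

\bibitem[BBS15]{BBS}
Bauerschmidt, R., Brydges, D.~C., and Slade, G.: Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. {\em Commun.~Math.~Phys.}~{\bf 337}, 817--877 (2015).

\bibitem[BS75]{BS}
Bleher, P.~M., and Sinai, Ya.~G.: Critical indices for Dyson's asymptotically-hierarchical models. {\em Commun.~Math.~Phys.}~{\bf 45}, 247--278 (1975).

\bibitem[BEI92]{BEI}
Brydges, D.~C., Evans, S.~N., and Imbrie, J.~Z.: Self-avoiding walk on a hierarchical lattice in four dimensions. {\em Ann.~Probab.}~{\bf 20}, 82--124 (1992).

\bibitem[BI03a]{BI1}
Brydges, D.~C., and Imbrie, J.~Z.: End-to-end distance from the Green's function for a hierarchical self-avoiding walk in four dimensions. {\em Commun.~Math.~Phys.}~{\bf 239}, 523--547 (2003). arXiv:math-ph/0205027.

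\bibitem[BI03b]{BI2}
Brydges, D.~C., and Imbrie, J.~Z.: Green's function for a hierarchical self-avoiding walk in four dimensions. {\em Commun.~Math.~Phys.}~{\bf 239}, 549--584 (2003).

\bibitem[CE78]{CE}
Collet, P., and Eckmann, J.-P.: {\em A Renormalization Group Analysis of the Hierarchical Model in Statistical Mechanics}. Lecture Notes in Physics 74. Berlin: Springer (1978).

\bibitem[GK83]{GK}
Gaw\c{e}dzki, K., and Kupiainen, A.: Non-Gaussian fixed points of the block spin transformation. Hierarchical model approximation. {\em Commun.~Math.~Phys.}~{\bf 89}, 191--220 (1983).

\bibitem[G99]{G}
G\"ottker-Schnetmann, J.: $O(N)$-invariant hierarchical renormalization group fixed points by algebraic numerical computation and $\epsilon$-expansion. arXiv:cond-mat/9909418.

\bibitem[HS92]{HS}
Hara, T., and Slade, G.: Self-avoiding walk in five or more dimensions. I. The critical behaviour. {\em Commun.~Math.~Phys.}~{\bf 147}, 101--136 (1992).

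\bibitem[HK92]{HK}
Hattori, T., and Kusuoka, S.: The exponent for the mean square displacement of self-avoiding random walk on the Sierpinski gasket. {\em Probab.~Theory Relat.~Fields} {\bf 93}, 273--284 (1992).

\bibitem[H22]{H}
Hutchcroft, T.: Critical cluster volumes in hierarchical percolation. arXiv:2211.05686.

\bibitem[KW94]{KW1}
Koch, H., and Wittwer, P.: A nontrivial renormalization group fixed point for the Dyson--Baker hierarchical model. {\em Commun.~Math.~Phys.}~{\bf 164}, 627--647 (1994).

\bibitem[KW95]{KW2}
Koch, H., and Wittwer, P.: Bounds on the zeros of a renormalization group fixed point. {\em Math.~Phys.~Electron.~J.}~{\bf 1} (1995). mp\_arc:95-202.

\bibitem[KO01]{KO}
K\"onig, W., and O'Connell, N.: Eigenvalues of the Laguerre process as non-colliding squared Bessel processes. {\em Electron.~Commun.~Probab.}~{\bf 6}, 107--114 (2001).

\bibitem[MS93]{MS}
Madras, N., and Slade, G.: {\em The Self-Avoiding Walk}. Boston: Birkh\"auser (1993).

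\bibitem[MSc08]{MSc}
Mitter, P.~K., and Scoppola, B.: The global renormalization group trajectory in a critical supersymmetric field theory on the lattice $\mathbb Z^3$. {\em J.~Stat.~Phys.}~{\bf 133}, 921--1011 (2008).

\bibitem[R69]{R}
Rotfel'd, S.~Yu.: The singular numbers of the sum of completely continuous operators. In: {\em Topics in Mathematical Physics}, Vol.~3, 73--78. New York: Consultants Bureau (1969).

\bibitem[Sch74]{Sch}
Schaefer, H.~H.: {\em Banach Lattices and Positive Operators}. Berlin: Springer (1974).

\bibitem[S18]{S}
Slade, G.: Critical exponents for long-range $O(n)$ models below the upper critical dimension. {\em Commun.~Math.~Phys.}~{\bf 358}, 343--436 (2018).

\end{thebibliography}
\end{document}
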